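\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notat}[thm]{Notation}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Hc}{\mathbb{H}^2_{\C}}
\newcommand{\Hb}{\overline{\mathbb{H}}{}^2_{\C}}
\newcommand{\dH}{\partial_\infty\Hc}
\newcommand{\Ad}{\operatorname{Ad}}

\title{Uniformizable Spherical CR Surgeries}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Take any link in the boundary at infinity of a convex cocompact complex hyperbolic surface, for instance in $S^3$, and any framing. We prove that surgery on this link gives a uniformizable spherical CR manifold, once the discs of the surgery are replaced by surfaces of large genus. We deduce that a closed prime 3-manifold without hyperbolic pieces has a uniformizable finite cover if and only if it is neither flat nor Sol. The same method uniformizes the structures found by Acosta on the Dehn surgeries of slope $-3+r$ of the figure eight knot complement.
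\end{abstract}

\section{Introduction}

Surgery on links produces every closed oriented 3-manifold, and Thurston's Dehn surgery theorem \cite{Thu} makes it the main source of hyperbolic structures. One would like a comparable tool for spherical CR structures, and above all for the \emph{uniformizable} ones. These are the quotients $\Omega_\Gamma/\Gamma$ of the domain of discontinuity of a discrete subgroup $\Gamma$ of $\mathrm{PU}(2,1)$. Two surgery theorems are available. That of Schwartz \cite{Sch} gives uniformizable structures, under hypotheses that include the porosity of the limit set. That of Acosta \cite{Aco} is easier to apply, but leaves open whether its structures are uniformizable. Both perturb a cusped structure, and such structures have been found one family at a time \cite{Sch,DF,Aco2,MX}. In this paper we prove a surgery theorem for arbitrary links, which needs no cusp and no deformation space. In exchange, the solid tori $D^2\times S^1$ of the surgery are replaced by products $S\times S^1$, where $S$ has large genus.

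The bound on the genus is linear, and this is enough to treat all graph manifolds up to finite covers. The method also answers Acosta's question for geometrically finite groups with horizontal unipotent cusps, such as the group of Deraux and Falbel \cite{DF}. Theorems \ref{thm_genus} and \ref{thm_dehn} are the general statements. They have the following consequences.

\begin{thm*}\leavevmode
\begin{enumerate}
\item Let $L$ be a framed link in $S^3$, and let $S$ be an oriented surface with one boundary component. If the genus of $S$ is large enough, the surgery on $L$ with $S\times S^1$ in place of each solid torus has a uniformizable spherical CR structure.
\item A closed orientable prime 3-manifold with no hyperbolic piece has a finite cover with a uniformizable spherical CR structure if and only if it is neither flat nor Sol.
\item There is $\delta>0$ such that, for every rational $r\in[0,\delta)$, the Dehn surgery of slope $-3+r$ of the figure eight knot complement has a uniformizable spherical CR structure.
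\end{enumerate}
\end{thm*}

In the second statement, the obstruction is due to Goldman \cite{Gol83}, and uniformizable circle bundles were constructed in \cite{GKL,AGG,AG}. The new case is that of manifolds with a nontrivial torus decomposition. For flat conformal structures, a result of this kind was proved by Kapovich \cite{Kap}; see also the plumbings of \cite{GLT}. The present paper does not decide whether a manifold with a hyperbolic piece always has a uniformizable finite cover.

Several ideas come from earlier work. Attaching handles along Legendrian curves imitates Eliashberg's construction of Stein manifolds \cite{Eli}. Gluing real and complex Fuchsian groups along a cyclic subgroup is an idea of Goldman, Kapovich and Leeb \cite{GKL}. Normal bundles of almost geodesic surfaces are the basic tool in the theory of almost Fuchsian groups, see \cite{Bro}. Theorem \ref{thm_dehn} extends Acosta's construction from the sphere to the ball. A general discreteness theorem for Dehn fillings, under a dynamical condition on the cusps, has been given by Weisman \cite{Wei}.

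Section \ref{sec_gen} sets up the pieces that we glue, and shows that a compact gluing is always uniformizable. Section \ref{sec_surg} states the two surgery theorems. Section \ref{sec_app} applies them to links in $S^3$, to graph manifolds and to the figure eight knot. The surgery theorems are proved in section \ref{sec_proof}.

\section{Generalities on $\Hc$ and on fillings}\label{sec_gen}

\subsection{The closed ball}

Let $G=\mathrm{PU}(2,1)$, with Lie algebra $\mathfrak g$. It acts smoothly on the closed ball $\Hb=\Hc\cup\dH$. A general reference is \cite{Gol99}.

\begin{notat}
In the Siegel model, $(z,t,u)\in\C\times\R\times[0,\infty)$ denotes the point $[-\frac12(|z|^2+u+it):z:1]$. These coordinates cover $\Hb\setminus\{\infty\}$, and $\dH$ is given by $u=0$. We use the one parameter subgroups
\[T_\sigma(z,t,u)=(z+\sigma,\;t+2\sigma\operatorname{Im}z,\;u),\qquad D_r(z,t,u)=(rz,r^2t,r^2u).\]
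We have $T_\sigma=\exp(\sigma\xi_0)$ and $\Ad(D_r)\xi_0=r\xi_0$, where
\[\xi_0=\begin{pmatrix}0&-1&0\\0&0&1\\0&0&0\end{pmatrix}.\]
Let $Q$ be the half-space $\{\operatorname{Re}z=0\}$. The map $(\sigma,q)\mapsto T_\sigma q$ is a diffeomorphism from $\R\times Q$ to $\Hb\setminus\{\infty\}$. A \emph{half-ball} of $Q$ is a closed Euclidean half-ball centred at $0=(0,0,0)$.
\end{notat}

\begin{rem}\label{rem_stab}
Let $\mathfrak g_0$ be the Lie algebra of the stabilizer of $0$. It consists of lower triangular matrices, so $\Ad(D_r)$ is bounded on $\mathfrak g_0$ for $r\geq1$. The group $G$ is transitive on the nonzero vectors tangent to the contact structure of $\dH$. The stabilizer of such a vector is a Heisenberg group, hence is contractible.
\end{rem}

\subsection{Fillings}

\begin{defn}
A \emph{filling} is a compact orbifold with boundary $\overline X$, locally modelled on $(G,\Hb)$, whose singular points are isolated and interior. Its boundary is a closed spherical CR manifold.
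\end{defn}

The next lemma is a form of Poincar\'e's polyhedron theorem. Thanks to it, all our verifications will be local.

\begin{lemma}\label{lem_filling}
A connected filling $\overline X$ is isomorphic to $(\Hc\cup\Omega_\Gamma)/\Gamma$, where $\Gamma$ is its holonomy group. In particular, $\Gamma$ is discrete and convex cocompact, and $\partial\overline X$ is uniformizable.
\end{lemma}

\begin{proof}
Two disjoint compact subsets of $\Hb$ meet $\Hc$ in sets at positive distance from each other. Cover $\overline X$ by finitely many charts and shrink them. We get $\epsilon>0$ such that every $\epsilon$-ball of the interior $X$ is the image of an $\epsilon$-ball of $\Hc$ contained in a chart. Hence $X$ is complete, $\Gamma$ is discrete, and the developing map identifies $X$ with $\Hc/\Gamma$.

On the universal cover of $\overline X$, the developing map is a local homeomorphism. It is injective on the interior, which is dense, so it is injective. Its image is $\Hc\cup\Omega'$, with $\Omega'$ open in $\dH$. The action on this set is proper, so $\Omega'\subset\Omega_\Gamma$. Finally $\overline X$ is compact and dense in the Hausdorff space $(\Hc\cup\Omega_\Gamma)/\Gamma$, so the two spaces are equal.
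\end{proof}

We will build fillings out of \emph{pieces}. A piece is a compact orbifold with corners modelled on $(G,\Hb)$, whose boundary consists of a part at infinity and of \emph{walls}. The walls are solid tori that meet the part at infinity transversely along their boundary. Two pieces can be glued along walls with isomorphic two-sided collars, provided that they lie on opposite sides.

\subsection{Normal bundles of geodesic surfaces}\label{sec_normal}

Relative Euler numbers of disc bundles are computed with the complex orientation of the total space. They do not depend on the orientation of the base.

\subsubsection{The real case}

Let $\Pi$ be the real plane $\{\operatorname{Im}z=t=0\}$, and let $\D$ be the closure of the real plane orthogonal to $\Pi$ at $o=(0,0,1)$. In a ball model centred at $o$, the plane $\Pi$ is the real disc and $\D=\{iy\mid y\in\R^2,\ |y|\leq1\}$. The infinitesimal transvection of direction $v\in\R^2\setminus\{0\}$ is the vector field $Z\mapsto v-(v\cdot Z)Z$. Its value at $iy$ is the nonzero real vector $v+(v\cdot y)y$. So it is nowhere tangent to $\D$, even along $\partial\D$, and the normal exponential map extends to a diffeomorphism
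\begin{equation}\label{eq_normal}
\mathrm{SO}_0(2,1)\times_{\mathrm{SO}(2)}\D\longrightarrow\Hb\setminus\partial_\infty\Pi .
\end{equation}

Thus every compact oriented surface $S$ modelled on $\Pi$ defines a piece $N_\R(S)$, which is a disc bundle over $S$. Multiplication by $i$ identifies it with the tangent disc bundle of $S$. This identification reverses the orientation, because $(e_1,e_2,ie_1,ie_2)$ is a negative basis of $\C^2$. Along $\partial S$ we use the section that corresponds to the tangent vector of $\partial S$. The relative Euler number of $N_\R(S)$ is then $-\chi(S)$.

\subsubsection{The complex case}

Let $\Pi_\C$ be the complex geodesic $\{z=0\}$. In the ball model, $\mathrm{SU}(1,1)$ acts by
\[(Z_1,Z_2)\longmapsto\left(\frac{\alpha Z_1+\beta}{\bar\beta Z_1+\bar\alpha},\ \frac{Z_2}{\bar\beta Z_1+\bar\alpha}\right),\]
and the discs $\{Z_1=\mathrm{const}\}$ fibre $\Hb\setminus\partial_\infty\Pi_\C$ over $\Pi_\C$. The formula shows that the square of the normal bundle is equivariantly isomorphic to the tangent bundle. A compact oriented surface $S$ modelled on $\Pi_\C$, together with a lift of its holonomy to $\mathrm{SU}(1,1)$, defines a piece $N_\C(S)$.

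\begin{lemma}\label{lem_complex}
Let $S$ have genus $b\geq1$ and two geodesic boundary components. There is a lift for which both boundary holonomies are transvections of $\Hc$. For the sections along $\partial S$ that are invariant under the transvection flows, the relative Euler number of $N_\C(S)$ is $-b$.
\end{lemma}

\begin{proof}
Lifts exist because $\pi_1(S)$ is free. A boundary holonomy is a transvection when its trace is positive. This happens exactly when the tangent vector field of that boundary component has a square root in the normal bundle, and the square root is then the invariant section.

The relative Euler number of $TS$ is $\chi(S)=-2b$, which is even. So the two traces have the same sign. If they are negative, multiply the lift by a character $\pi_1(S)\to\{\pm1\}$ that is nontrivial on both boundary curves. The relative Euler number of the normal bundle is then $\chi(S)/2$.
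\end{proof}

\subsection{Flat forms}

To bend the pieces $N_\R(S)$, we use 1-forms $\omega$ on $S$ with values in $\mathfrak g$. Such a form is \emph{flat} if $\omega=h^{-1}dh$ for a map $h:\widetilde S\to G$. The map $h$ is then equivariant for a representation of $\pi_1(S)$, the holonomy of $\omega$. Replacing $h$ by $hw$, where $w$ is a map from $S$ to $G$, is called a gauge transformation. Forms are compared in the $\mathcal C^0$ topology.

\begin{defn}
A flat form $\omega$ is \emph{transverse} if, for every nonzero $v\in TS$, the vector field $\omega(v)$ is nowhere tangent to $\D$.
\end{defn}

If $\omega$ is transverse, then $(x,y)\mapsto h(x)y$ is a local diffeomorphism from $\widetilde S\times\D$ to $\Hb$, and it makes $S\times\D$ a piece. On a compact surface, transversality is an open condition. A field of orthonormal frames on a surface $S$ modelled on $\Pi$ defines a flat form with values in $\mathfrak{so}(2,1)$. This form is transverse, and its piece is $N_\R(S)$.

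\begin{lemma}\label{lem_ext}
Let $F$ be a one-holed torus and $V$ a closed collar of $\partial F$. Let $\omega_0$ be a flat form on $F$ whose holonomy has trivial centralizer in $G$. For every $\epsilon>0$ there is $\epsilon'>0$ such that any flat form on $V$ that is $\epsilon'$-close to $\omega_0$ agrees near $\partial F$ with a flat form on $F$ that is $\epsilon$-close to $\omega_0$.
\end{lemma}

\begin{proof}
Let $(A_0,B_0)$ be the holonomy of $\omega_0$ on standard generators. Modifying $\omega_0$ in two strips dual to the generators, we get a smooth family of flat forms $\omega_{A,B}$ with holonomy $(A,B)$, for $(A,B)$ near $(A_0,B_0)$, such that $\omega_{A_0,B_0}=\omega_0$. As the centralizer is trivial, the commutator map $G\times G\to G$ is a submersion at $(A_0,B_0)$, see \cite{Gol84}.

Given $\omega$ on $V$ close to $\omega_0$, we can therefore choose $(A,B)$ near $(A_0,B_0)$ so that $\omega_{A,B}$ and $\omega$ have the same holonomy along $\partial F$. On $V$ these two forms differ by a gauge transformation $\exp\zeta$, with $\zeta$ small in the $\mathcal C^1$ topology. Multiply $\zeta$ by a fixed cut-off function, equal to $1$ near $\partial F$ and supported in $V$. Applying the resulting gauge transformation to $\omega_{A,B}$ gives the required form.
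\end{proof}

\section{Uniformizable surgeries}\label{sec_surg}

\subsection{Surgeries with genus}

Let $\overline X_0$ be a filling, possibly disconnected, and let $L$ be an oriented link in $M_0=\partial\overline X_0$. Fix a reference framing of $L$, so that the framings of a component $K$ are described by integers $f(K)$. In $S^3$ we take the Seifert framing of each component.

\begin{defn}
Let $\Sigma$ be a compact oriented surface without closed components, with $\partial\Sigma$ identified with $L$. Let $f$ be a framing of $L$. We denote by $\overline X(\Sigma,f)$ the oriented orbifold obtained by attaching $\Sigma\times D^2$ to $\overline X_0$ along $L\times D^2$, using $f$. Its boundary
\[M(\Sigma,f)=\bigl(M_0\setminus (L\times \operatorname{int}D^2)\bigr)\cup\bigl(\Sigma\times S^1\bigr)\]
is called a \emph{surgery with genus} on $L$.
\end{defn}

If $\Sigma$ is a union of discs, this is the usual integral surgery. For a component $S$ of $\Sigma$, let $g(S)$ be its genus and let $f(S)=\sum_{K\subset\partial S}f(K)$. The space $\overline X(\Sigma,f)$ depends on $f$ only through the numbers $f(S)$. Attaching a disc bundle over $S$ of relative Euler number $e$, with framing $f'$, amounts to taking $f(S)=f'(S)+e$.

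Every link is isotopic to a Legendrian link, so the hypothesis of the next theorem is not a restriction.

\begin{thm}\label{thm_genus}
Suppose that $L$ is Legendrian, and let $t(K)$ be the contact framing of the component $K$. There are integers $c(K)$ with the following property. If every component $S$ of $\Sigma$ satisfies
\begin{equation}\label{eq_range}
\sum_{K\subset\partial S}c(K)-g(S)\ \leq\ f(S)\ \leq\ 2g(S)-2+\sum_{K\subset\partial S}\bigl(t(K)+1\bigr),
\end{equation}
then $\overline X(\Sigma,f)$ is diffeomorphic, preserving orientations, to a filling. In particular, every component of $M(\Sigma,f)$ has a uniformizable spherical CR structure.

The integer $c(K)$ depends only on the component of $\overline X_0$ that contains $K$, and on the framed link in that component.
\end{thm}

\begin{rem}
For a fixed framing, \eqref{eq_range} holds as soon as the genera are large. If $\overline X_0$ is a manifold, so is $\overline X(\Sigma,f)$, and the uniformizing groups are torsion free.
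\end{rem}

\subsection{Dehn surgeries}

A \emph{horizontal unipotent} element is a conjugate of $T_1$. An elliptic element is \emph{of type} $(\frac pn,\frac{\pm1}n)$, with $p$ and $n$ coprime, if it is conjugate to the rotation of the ball of angles $\frac{2\pi p}{n}$ and $\pm\frac{2\pi}{n}$. Together with the loxodromic elements, these are the peripheral holonomies for which the theorem of \cite{Aco} gives a Dehn surgery.

\begin{thm}\label{thm_dehn}
Let $\Gamma_0\subset G$ be a geometrically finite group acting freely on $\Omega_{\Gamma_0}$. Suppose that its maximal parabolic subgroups are, up to conjugacy, the cyclic groups generated by horizontal unipotent elements $U_1,\dots,U_k$.

Let $\rho:\Gamma_0\to G$ be close enough to the inclusion, and suppose that each $\rho(U_j)$ is loxodromic, or elliptic of some type $(\frac pn,\frac{\pm1}n)$. Then $\rho(\Gamma_0)$ is discrete and convex cocompact. Its manifold at infinity is the Dehn surgery of $\Omega_{\Gamma_0}/\Gamma_0$ associated with $\rho$ in \cite{Aco}.
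\end{thm}

\section{Links, graph manifolds and the figure eight knot}\label{sec_app}

\subsection{Links in $S^3$}

The closed ball is a filling, so theorem \ref{thm_genus} gives the first statement of the introduction. Here are two consequences.

\begin{prop}
Every closed oriented 3-manifold is the image, under a map of degree one, of a closed uniformizable spherical CR manifold. Every symmetric integer matrix is the intersection form of a convex cocompact complex hyperbolic surface.
\end{prop}

\begin{proof}
Write the manifold as an integral surgery on a link $L\subset S^3$, or write the matrix as the linking matrix of a framed link $L$. Attach to each component a surface of large genus with one boundary curve. Collapsing each surface onto a disc gives the map of degree one. The intersection form of $\overline X(\Sigma,f)$ is the linking matrix.
\end{proof}

\begin{rem}
The upper bound in \eqref{eq_range} cannot be improved in general. A filling without singular points is an aspherical complex surface with strictly pseudoconvex boundary, so its complex structure can be deformed to a Stein one \cite{BdO}. A closed surface of genus $g'\geq1$ embedded in it, and nonzero in homology, then has self-intersection at most $2g'-2$ \cite{LM}. For a knot of genus $g_0$ in $S^3$ this forces $f\leq 2(g(S)+g_0)-2$. This is the bound of \eqref{eq_range} when $t(K)=2g_0-1$, which is attained by the unknot and by the positive torus knots.
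\end{rem}

\subsection{Graph manifolds}

\begin{thm}\label{thm_graph}
Let $M$ be a closed orientable prime 3-manifold whose geometric decomposition has no hyperbolic piece. Then $M$ has a finite cover with a uniformizable spherical CR structure if and only if $M$ is neither flat nor Sol.
\end{thm}

\begin{proof}
Closed flat and Sol manifolds have no spherical CR structure \cite{Gol83}, and their finite covers are again flat or Sol. For the converse we distinguish three cases.

\paragraph{Case 1: $M$ is modelled on $S^3$, $S^2\times\R$ or Nil.}
A finite cover of $M$ is uniformized by the trivial group, a cyclic loxodromic group or a lattice of the Heisenberg group, respectively.

\paragraph{Case 2: $M$ is a Seifert manifold with hyperbolic base.}
A finite cover is a circle bundle of some Euler number $e$ over a surface of genus $g\geq2$. Take a cover of degree $k$ of the base, and then a fibrewise cover of degree $k$. We get the bundle of Euler number $e$ over the surface of genus $1+k(g-1)$. This is a surgery with genus on the unknot, and \eqref{eq_range} holds for large $k$.

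\paragraph{Case 3: $M$ is not geometric.}
After passing to a finite cover, we may assume that $M$ is a union of products $S_v\times S^1$, where $S_v$ is orientable with $\chi(S_v)<0$, and that the fibres of adjacent products have intersection number $\pm1$ \cite{KL}. On each boundary torus of $S_v\times S^1$, the fibre of the adjacent product is homologous, up to sign, to the boundary curve of $S_v$ plus $q$ times the fibre. Let $q_0$ be a bound for all these integers $|q|$, and let $d_0$ be a bound for the number of boundary components of the $S_v$.

Fix $k\geq2$. Closing $S_v$ with cone points of order $k$ gives an orbifold, which is hyperbolic for $k$ large. So $S_v$ has a finite cover $S'_v$, of some degree $m_v$, that has degree $k$ on every boundary curve. Cover $S_v\times S^1$ by $S'_v\times S^1$, with degree $k$ on the fibre. Over each boundary torus $T$, every component of this cover corresponds to the subgroup $kH_1(T)$.

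Let $m$ be a common multiple of the $m_v$, and take $m/m_v$ copies of $S'_v\times S^1$. Each side of each torus $T$ now has $m/k$ preimages, and we glue them in pairs. A component $M'$ of the result is a finite cover of $M$, with the same integers $q$. If $S'_v$ has genus $g$ and $d$ boundary components, then $d\leq d_0m_v/k$ and $2g-2+d\geq m_v$. Hence
\begin{equation}\label{eq_genus}
g\ \geq\ \frac12\left(\frac{k}{d_0}-1\right)d .
\end{equation}

A collar of a gluing torus of $M'$ is diffeomorphic to the exterior of the Hopf link, with the two fibres as meridians. The meridian of each component of the Hopf link is the Seifert longitude of the other one. Therefore $M'$ is a surgery with genus, in which $\overline X_0$ is a disjoint union of balls, each with a Hopf link in its boundary. The components of $\Sigma$ are copies of the $S'_v$, and $|f(S'_v)|\leq q_0d$.

Use the same Legendrian Hopf link in all the balls. The integers $c(K)$ and $t(K)$ are then bounded independently of $k$. By \eqref{eq_genus}, condition \eqref{eq_range} holds for large $k$, and theorem \ref{thm_genus} applies.
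\end{proof}

\subsection{The figure eight knot complement}

\begin{prop}
There is $\delta>0$ such that, for every rational $r\in[0,\delta)$, the Dehn surgery of slope $-3+r$ of the figure eight knot complement is the manifold at infinity of a convex cocompact subgroup of $\mathrm{PU}(2,1)$.
\end{prop}

\begin{proof}
Let $\Gamma_0$ be the group of the Deraux--Falbel uniformization. It is geometrically finite and acts freely on its domain of discontinuity. It has one conjugacy class of maximal parabolic subgroups, generated by a horizontal unipotent element $U_1$ \cite{DF,Der}.

The deformations of the holonomy used in \cite[\S4.3]{Aco} factor through $\Gamma_0$, as explained there, and are parametrized by the trace of $U_1$. They include representations arbitrarily close to the inclusion for which $U_1$ becomes loxodromic, and these give the slope $-3$. For coprime $p,n>0$ with $p/n$ small, they also include a representation for which $U_1$ becomes of type $(\frac pn,\frac{-1}n)$. This one gives the slope $-3+p/n$, and it tends to the inclusion when $p/n\to0$. Theorem \ref{thm_dehn} applies to all of them.
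\end{proof}

For $0<r<1$ these manifolds are hyperbolic \cite{Thu}.

\section{Proof of theorems \ref{thm_genus} and \ref{thm_dehn}}\label{sec_proof}

In both proofs we cut along walls, glue new pieces, and conclude with lemma \ref{lem_filling}. Sections \ref{sec_wall} to \ref{sec_end} prove theorem \ref{thm_genus}, and section \ref{sec_dehn} proves theorem \ref{thm_dehn}.

\subsection{A wall around a Legendrian knot}\label{sec_wall}

Let $K$ be a Legendrian knot in $M_0$, parametrized by $\R/\Z$. Develop it to a curve $\widetilde K:\R\to\dH$, with $\widetilde K(s+1)=\gamma\widetilde K(s)$ for some $\gamma\in G$. By remark \ref{rem_stab}, there is a smooth map $k:\R\to G$ such that $k(s+1)=\gamma k(s)$ and $k(s)$ sends the vector $\xi_0(0)$ to $\widetilde K'(s)$. Then $k^{-1}k'=\xi_0+p(s)$, where $p$ is periodic with values in $\mathfrak g_0$.

For a positive integer $n$, put $k_n(\sigma)=k(\sigma/n)D_{1/n}$. Using remark \ref{rem_stab} again, we have uniformly in $\sigma$
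\begin{equation}\label{eq_blowup}
k_n^{-1}k_n'=\xi_0+\tfrac1n\Ad(D_n)\,p(\sigma/n)=\xi_0+O(1/n).
\end{equation}

The map $(s,q)\mapsto k(s)q$, for $q\in Q$ near $0$, parametrizes a tubular neighbourhood of $K$ in $\overline X_0$. Since $G$ preserves the contact structure, it induces the contact framing. So, for any fixed half-ball $A\subset Q$ and $n$ large, the map $(\sigma,q)\mapsto k_n(\sigma)q$ gives coordinates $\R/n\Z\times A$ on an arbitrarily thin tubular neighbourhood of $K$.

Fix $r_0>0$, and let $V_n=\R/n\Z\times[r_0,2r_0]$. We define
\[\Psi_n:V_n\times\D\to\overline X_0,\qquad \Psi_n(\sigma,r,y)=k_n(\sigma)D_r\,y .\]

\begin{lemma}\label{lem_wall}
For $n$ large, $\Psi_n$ is an embedding. The wall $\{r=2r_0\}$ cuts off a thin tubular neighbourhood of $K$, which lies on the side $r<2r_0$. The fibres $\D$ of the wall are isotopic to meridian discs, and its constant sections give the contact framing.
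\end{lemma}

\begin{proof}
The elements $T_\sigma D_r$ act simply transitively on $\Pi$. By \eqref{eq_normal}, the model map $\Psi(\sigma,r,y)=T_\sigma D_ry$ is a diffeomorphism from $\R\times\R_{>0}\times\D$ onto $\Hb\setminus\partial_\infty\Pi$. In the coordinates $(\sigma,q)$, its image is $\R\times(Q\setminus\{0\})$, and it commutes with translations in $\sigma$. The projection of $\D$ to $Q$ is a disc that meets each orbit of dilations once and transversely. Hence all the assertions hold for $\Psi$.

By \eqref{eq_blowup}, the map $(\sigma,\sigma')\mapsto k_n(\sigma)^{-1}k_n(\sigma+\sigma')$ converges to $(\sigma,\sigma')\mapsto T_{\sigma'}$ in the $\mathcal C^1$ topology, uniformly for $\sigma\in\R$ and $\sigma'$ bounded. So $\Psi_n$, read in the coordinates $\R/n\Z\times A$ with $A$ large, is uniformly $\mathcal C^1$-close to $\Psi$ when $n$ is large. Both maps send $V_n\times\partial\D$ to the boundary at infinity. Thus $\Psi_n$ is an embedding, isotopic to $\Psi$ as a map of pairs.
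\end{proof}

The structure induced by $\Psi_n$ on $V_n\times\D$ is that of the flat form $\omega_n=h_n^{-1}dh_n$, where $h_n(\sigma,r)=k_n(\sigma)D_r$. By \eqref{eq_blowup}, this form is uniformly $O(1/n)$-close to the form of the frame field $T_\sigma D_r$ on a horocyclic band of $\Pi$.

\subsection{From the wall to a closed geodesic}

We now continue the band $V_n$ by a surface that ends on an unbent closed geodesic. Each unit of length of the band receives one handle, which absorbs the error $O(1/n)$.

\begin{notat}
Fix an oriented surface modelled on $\Pi$, of genus one, with one cusp and one geodesic boundary component. Normalize the holonomy of the cusp to be $T_1$. Choose $r_0$ so that $\{T_\sigma D_ro\mid r\geq r_0\}/\langle T_1\rangle$ embeds in the surface, and remove the part $r>2r_0$. We obtain a compact surface $Y$, with a collar $V=\R/\Z\times[r_0,2r_0]$ of its horocyclic boundary. The frame field $T_\sigma D_r$ extends from $V$ to $Y$. Let $\omega_0$ be the corresponding flat form.

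Let $\alpha$ be an embedded arc joining the two boundary components of $Y$. Let $Y_n$ be the cyclic cover of degree $n$ dual to $\alpha$. It has genus $n$ and two boundary components, and the preimage of $V$ is $V_n$.
\end{notat}

\begin{lemma}\label{lem_block}
For $n$ large, there is a transverse flat form on $Y_n$ that equals $\omega_n$ near the horocyclic boundary and $\omega_0$ near the geodesic boundary. It tends uniformly to $\omega_0$ as $n\to\infty$.
\end{lemma}

\begin{proof}
Let $W\subset Y$ be the union of the half $\{r\geq\frac32r_0\}$ of $V$, a collar of the geodesic boundary, and a strip along $\alpha$ that meets $V$ in a rectangle. Let $W_n$ be its preimage in $Y_n$.

We first define the form on $W_n$. We take $\omega_n$ on the half of $V_n$, and $\omega_0$ outside $V_n$. Each of the $n$ strips meets $V_n$ in a rectangle. On this rectangle, $\omega_n$ is obtained from $\omega_0$ by a gauge transformation that is $O(1/n)$-close to the identity in the $\mathcal C^1$ topology. We cut off this transformation between $r=\frac32r_0$ and $r=r_0$. This gives a flat form on $W_n$ that is uniformly $O(1/n)$-close to $\omega_0$.

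The complement of a slightly smaller set than $W$ is a one-holed torus $F\subset Y$, with a collar of $\partial F$ contained in $W$. Its preimage in $Y_n$ consists of $n$ copies of $F$. The holonomy of $\omega_0$ on $F$ is a nonelementary subgroup of $\mathrm{SO}_0(2,1)$. It is irreducible on $\C^3$, so its centralizer in $G$ is trivial. Lemma \ref{lem_ext} extends the form over each copy of $F$, with constants that do not depend on $n$ or on the copy. The result tends uniformly to $\omega_0$, so it is transverse for $n$ large.
\end{proof}

We obtain a piece $Y_n\times\D$. As an oriented disc bundle with sections along the boundary, it is $N_\R(Y_n)$. Near the geodesic boundary it also has the geometric structure of $N_\R(Y_n)$. Near the horocyclic boundary, $\Psi_n$ identifies it with a collar of the wall of lemma \ref{lem_wall}, on the side of the neighbourhood of $K$. So it can be glued to the complement of that neighbourhood.

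\subsection{Lowering the Euler number}\label{sec_junction}

Real pieces have positive Euler number. To lower it we insert a complex piece, by means of the following junction.

The dilations act freely and properly on $\Hb\setminus\{0,\infty\}$, and the quotient is a closed 3-ball $B$. They are the transvections along the geodesic from $0$ to $\infty$, which lies in both $\Pi$ and $\Pi_\C$. Let $D_\lambda$ be the dilation of translation length $\ell$. Then
\[E=(\Hb\setminus\{0,\infty\})/\langle D_\lambda\rangle\simeq S^1\times B .\]

Consider the points of the half-plane $\{\operatorname{Re}z>0\}$ of $\Pi$ at distance at least $R$ from the geodesic. The closure in $E$ of the union of the normal discs at these points has the form $S^1\times B_\R$. Here $B_\R$ is a neighbourhood of a point of $\partial B$, cut off by one normal disc. The half-plane $\{t>0\}$ of $\Pi_\C$ defines $S^1\times B_\C$ in the same way. As $R\to\infty$, the sets $B_\R$ and $B_\C$ shrink to the classes of $(1,0,0)$ and $(0,1,0)$. We fix $R$ so that they are disjoint; this choice does not depend on $\ell$. By the collar lemma, we can then fix $\ell$ so that simple closed geodesics of length $\ell$, in surfaces modelled on $\Pi$ or $\Pi_\C$, have collars of width $R+1$.

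Let $J$ be the closure of the complement of $S^1\times(B_\R\cup B_\C)$ in $E$. The complement of $B_\R\cup B_\C$ in $B$ is a product $[0,1]\times D^2$. So $J$ is a disc bundle over an annulus, with one real wall and one complex wall. Its relative Euler number is zero for the sections invariant under the dilations.

\begin{lemma}\label{lem_insert}
Let $S$ be a compact oriented surface modelled on $\Pi$. Suppose that it contains a simple closed geodesic $\beta$ of length $\ell$, with its collar, and let $b\geq1$. One can modify $N_\R(S)$ over the collar of $\beta$ to get a disc bundle over an oriented surface $S'$ of genus $g(S)+b$, with relative Euler number $-\chi(S')-3b$.
\end{lemma}

\begin{proof}
Take a piece $N_\C(S_\C)$ as in lemma \ref{lem_complex}, with genus $b$ and boundary lengths $\ell$. Remove from $S$ and from $S_\C$ the open $R$-neighbourhoods of $\beta$ and of $\partial S_\C$. The four new walls have the same collars as the walls of $J$, and the pieces lie on the side opposite to $J$. We join each real wall to a complex wall by a copy of $J$.

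A real wall can be glued in two ways, which differ by the complex reflection preserving the half-plane of $\Pi$ and reversing its boundary geodesic. We choose the gluings so that the orientations of $S$ and $S_\C$ extend to the new base $S'$. The invariant sections on the real walls are those of section \ref{sec_normal}. So the relative Euler numbers add up to $-\chi(S)-b$. Finally, $\chi(S')=\chi(S)-2b$.
\end{proof}

\subsection{End of the proof of theorem \ref{thm_genus}}\label{sec_end}

Choose disjoint tubular neighbourhoods of the components of $L$ in $\overline X_0$. In the neighbourhood of $K$, choose Legendrian stabilizations of $K$ with contact framings $t(K)-1$ and $t(K)-2$. Let $n(K)$ be large enough for lemmas \ref{lem_wall} and \ref{lem_block} to apply to these three knots, inside the chosen neighbourhood and with both directions of parametrization. Put
\[c(K)=3n(K)+t(K)+2 .\]
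This choice involves only the component of $\overline X_0$ that contains $K$.

Let $S$ be a component of $\Sigma$, of genus $g$ and with $d\geq1$ boundary components. In what follows, sums are taken over $K\subset\partial S$. By the upper bound in \eqref{eq_range}, we can write
\[2g-2+d+\sum t(K)-f(S)=3b+j,\qquad b\geq0,\quad j\in\{0,1,2\}.\]
By the lower bound, $3b+j\leq3g-2-d-3\sum n(K)$. Hence the integer $g'=g-b-\sum n(K)$ is at least $1$.

Replace one component of $\partial S$ by its $j$-fold stabilization. For each component $K$, remove the neighbourhood given by lemma \ref{lem_wall} and glue the piece $Y_{n(K)}\times\D$ in its place. We parametrize $K$ in the direction that makes the orientation of $Y_{n(K)}$ agree with that of $S$.

Using Fenchel--Nielsen coordinates, choose a connected oriented surface $S_0$ modelled on $\Pi$, of genus $g'$, with $d$ geodesic boundary components whose lengths are those of the geodesic boundaries of the $Y_{n(K)}$. As $g'\geq1$, we can require that $S_0$ contain in its interior a simple closed geodesic of length $\ell$. Glue $N_\R(S_0)$ to the $d$ free walls, respecting the orientations of the bases. If $b\geq1$, apply lemma \ref{lem_insert} inside $S_0$.

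We have attached a disc bundle over an oriented surface of genus $g$ with $d$ boundary components. Its relative Euler number for the contact framings is $2g-2+d-3b$. Its total framing is therefore
\[2g-2+d-3b+\sum t(K)-j=f(S).\]
After doing this for every component of $\Sigma$, no wall is left, and we have a filling. Removing the neighbourhoods of lemma \ref{lem_wall} does not change the diffeomorphism type of $\overline X_0$, and turns the walls into framed tubular neighbourhoods of the components of $L$. So the filling is diffeomorphic to $\overline X(\Sigma,f)$. Lemma \ref{lem_filling} completes the proof. \qed

\subsection{Proof of theorem \ref{thm_dehn}}\label{sec_dehn}

The cusps are treated independently, so we write the proof for one cusp, with $U_1=T_1$. Put $U=\rho(T_1)$, let $\xi$ be the logarithm of $U$ close to $\xi_0$, and let $\phi_\sigma=\exp(\sigma\xi)$.

\subsubsection{Deforming the compact part}

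Since $\Gamma_0$ is geometrically finite, the only end of $(\Hc\cup\Omega_{\Gamma_0})/\Gamma_0$ is a cusp end \cite{Bow}. In the coordinates $(\sigma,q)$, a neighbourhood of this end is $\R/\Z\times(Q\setminus A)$, for a large half-ball $A$. Its complement is a piece $P$, whose wall is the product of $\R/\Z$ and the hemisphere bounding $A$. Enlarging $A$, we may assume that the coordinates are valid on a two-sided collar of the wall.

Let $\widehat P$ be the preimage in $\Hb$ of a small neighbourhood of $P$. We use the usual proof of the Ehresmann--Thurston principle \cite{BG}. For $\rho$ close to the inclusion, there is a smooth map $a:\widehat P\to G$ such that
\[a(\gamma x)=\rho(\gamma)\,a(x)\,\gamma^{-1}\qquad(\gamma\in\Gamma_0),\]
and which is $\mathcal C^1$-close to $1$ on a compact fundamental domain. It is obtained by patching local solutions with a partition of unity. Near a singular point we take a constant solution, which exists because representations of a finite group are locally rigid. On the collar of the wall we take $a(T_\sigma q)=\phi_\sigma T_{-\sigma}$.

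The map $x\mapsto a(x)x$ is then a $\rho$-equivariant local diffeomorphism that preserves the boundary at infinity. It gives $P$ a new structure, with holonomy $\rho$. On the collar of the wall, its developing map is $(\sigma,q)\mapsto\phi_\sigma q$.

\subsubsection{The tube is embedded}

Let $A'$ be a half-ball slightly larger than $A$.

\begin{lemma}\label{lem_tube}
For $U$ close enough to $T_1$, the map $(\sigma,q)\mapsto\phi_\sigma q$ is an embedding of $\R\times A'$ if $U$ is loxodromic, and of $\R/n\Z\times A'$ if $U$ is of type $(\frac pn,\frac{\pm1}n)$.
\end{lemma}

\begin{proof}
Let $\mu_1,\mu_2,\mu_3$ be the eigenvalues of $\xi$, which are small, and put $\mu=\mu_1-\mu_2$. In the loxodromic case we order them so that $\mu$ is real and nonzero. In the elliptic case we order them so that $\mu=\pm2\pi i/n$, and we note that $\phi_n=1$ in $G$. Let $\lambda$ be the first coordinate on $\C^3$, and consider the linear forms
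\[\lambda_1=\lambda\circ(\xi-\mu_2)(\xi-\mu_3),\qquad\lambda_2=\lambda\circ(\xi-\mu_1)(\xi-\mu_3).\]
By the Cayley--Hamilton theorem, $\lambda_j\circ\xi=\mu_j\lambda_j$. Moreover $\lambda_1-\lambda_2=\mu\,\lambda\circ(\xi-\mu_3)$.

Lift the points of $A'$ with third coordinate $1$. When $\xi\to\xi_0$, the form $\lambda_2$ tends uniformly on $A'$ to $\lambda\circ\xi_0^2=-1$. So the function $\tau=\lambda_1/\lambda_2$ satisfies
\[\tau=1+O(|\mu|)\ \text{ on }A',\qquad \tau\circ\phi_\sigma=e^{\sigma\mu}\,\tau ,\]
with a constant that depends only on $A'$.

If $\phi_\sigma A'$ meets $A'$, it follows that $e^{\sigma\mu}=1+O(|\mu|)$. Thus $|\sigma|\leq C$ in the loxodromic case, and $|\sigma|\leq C$ modulo $n$ in the elliptic case, where $C$ depends only on $A'$. On $[-C,C]\times A'$, our map is $\mathcal C^1$-close to the embedding $(\sigma,q)\mapsto T_\sigma q$, so it is an embedding. The whole map is therefore an injective local diffeomorphism.
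\end{proof}

\subsubsection{Gluing the cap}

Let $\mathcal T=\bigcup_\sigma\phi_\sigma A$. By lemma \ref{lem_tube}, this tube contains no fixed point of $U$.

\paragraph{Case 1: $U$ is loxodromic.}
The group $\langle U\rangle$ acts freely, properly and cocompactly on the complement in $\Hb$ of its two fixed points. Let $N$ be the quotient of the closure, in this complement, of the exterior of $\mathcal T$.

\paragraph{Case 2: $U$ is of type $(\frac pn,\frac{\pm1}n)$.}
The finite group $\langle U\rangle$ acts freely on $\Hb$ outside one interior point. Let $N$ be the quotient of the closure of $\Hb\setminus\mathcal T$.

\medskip
In both cases $N$ is a piece with a single wall. The collar of this wall has developing map $(\sigma,q)\mapsto\phi_\sigma q$, with $\sigma\in\R/\Z$. The piece $N$ lies on the side $q\notin A$, and $P$ lies on the side $q\in A$. So $P\cup N$ is a filling. The holonomy group of $N$ is $\langle U\rangle$, so that of $P\cup N$ is $\rho(\Gamma_0)$. By lemma \ref{lem_filling}, this group is discrete and convex cocompact, and it uniformizes the boundary of $P\cup N$.

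This boundary is the deformed compact part of $\Omega_{\Gamma_0}/\Gamma_0$, glued to the quotient by $\langle U\rangle$ of the exterior of a flow-invariant tube in $\dH$. That is the construction of cases 1 and 2 in \cite[\S5]{Aco}, where the result is identified as a Dehn surgery and its slope is computed. \qed

\end{document}
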